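\documentclass[11pt]{amsart}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Prop}[Lm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Lm]{Definition}
\newtheorem{Rk}[Lm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\bc}{\mathbf c}
\newcommand{\bF}{\mathbf F}
\newcommand{\bff}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Non-collision singularities for arbitrary masses]{Non-collision singularities in the planar $N$-body problem with arbitrary masses}
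\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the planar Newtonian $N$-body problem has non-collision singularities for every $N\geq4$, every choice of positive masses and every nonzero energy. For $N=4$ this answers a question of Xue. In our solutions a binary shuttles between two other bodies, and is accelerated at each end by passing close to a collinear triple collision. The proof combines an explicit solution of the variational equation along Euler's parabolic orbit, a degree argument and analytic continuation. It uses no numerical computation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}
Let $Q_1,\dots,Q_N\in\R^2=\C$ be point masses moving according to
\begin{equation}\label{EqNewton}
\ddot Q_j=\sum_{l\neq j}m_l\frac{Q_l-Q_j}{|Q_l-Q_j|^3},
\end{equation}
with the center of mass at rest at the origin. A solution has a \emph{non-collision singularity} at a time $t^*<\infty$ if it is free of collisions on $[0,t^*)$ and the configuration has no finite limit as $t\uparrow t^*$. We assume $N\geq4$ and label the bodies so that
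\begin{equation}\label{EqLabel}
\max(m_3,m_4)\leq\min(m_1,m_2).
\end{equation}

\begin{Def}
A solution of \eqref{EqNewton} is a {\bf shuttling singular solution} if it is free of collisions on a bounded interval $[0,t^*)$ and there are times $t_j\uparrow t^*$ such that
\begin{itemize}
\item $|Q_1(t_j)-Q_2(t_j)|\to\infty$;
\item the diameter of $\{Q_1,Q_3,Q_4\}$ at time $t_j$ tends to zero along odd $j$;
\item the diameter of $\{Q_2,Q_3,Q_4\}$ at time $t_j$ tends to zero along even $j$.
\end{itemize}
\end{Def}

\begin{Thm}\label{ThMain}
For every $N\geq4$ and all positive masses $m_1,\dots,m_N$, the planar $N$-body problem has a non-collision singularity.

Moreover, for every $h\neq0$ and every sequence $\delta_j>0$ there is a shuttling singular solution of energy $h$ with $t_{j+1}-t_j\leq\delta_j$ for all $j$.
\end{Thm}

\begin{Rk}
There are no non-collision singularities when $N\leq3$ \cite{Pa}, and a planar solution is also a solution in $\R^d$. So in every dimension $d\geq2$, and whatever the masses, such singularities exist if and only if $N\geq4$.
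\end{Rk}

\begin{Rk}
The proof shows that initial conditions of singular solutions accumulate on every initial condition which leads to an admissible triple collision, in the sense of Definition \ref{DefAdm}.
\end{Rk}

\begin{Rk}\label{RkLimits}
We use the relative motion of $Q_1$ and $Q_2$ across the line joining them. For this reason the construction does not cover four bodies with zero angular momentum. Nor does it apply when $Q_1$ and $Q_2$ are held fixed, so it does not extend the symbolic dynamics of the model in \cite{XD} to other masses. We also make no claim for $h=0$.
\end{Rk}

\subsection{Motivations}
\subsubsection{The Painlev\'e conjecture and the role of the masses}
Painlev\'e conjectured that non-collision singularities occur as soon as $N\geq4$. Mather and McGehee \cite{MM} found collinear four-body motions which become unbounded in finite time, at the price of infinitely many regularized binary collisions. Collision-free examples were given by Xia \cite{Xia} for five bodies in space and by Gerver \cite{G} for a large number of bodies in the plane. Both rely on symmetries that force equalities among the masses.

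Xue and Dolgopyat \cite{XD} constructed singular solutions for a model of the planar four-body problem, with two fixed centers and two moving bodies of the same small mass $\mu$. Xue \cite{Xu} then let the centers move and proved the conjecture for $N=4$, with masses $(1,1,\mu,\mu)$, $\mu\ll1$. Gerver, Huang and Xue \cite{GHX} obtained four-body examples with comparable masses. In their theorem $m_3=m_4$, and $(m_1,m_2)$ belongs to a residual subset of a certain open set.

Each of these results concerns a set of mass vectors of measure zero. Question 2 of \cite{Xu} asks whether the four-body problem has non-collision singularities for every choice of positive masses. The same paper proposes, without carrying it out, adding distant bodies in order to treat $N>4$. Theorem \ref{ThMain} answers the question affirmatively, for all $N\geq4$ at once.

\subsubsection{Origin of the methods}
We use McGehee's blow-up \cite{McG}. The plan of perturbing one triple collision orbit into the next comes from \cite{MM} and \cite{Xia}. A binary traveling between two single bodies is the configuration of \cite{GHX}, where the collisions are equilateral; ours are collinear. Steering a long flight by small changes of direction and of period is the mechanism of \cite{XD,Xu}.

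Moeckel \cite{Mo} and Moeckel and Montgomery \cite{MoMo} used parabolic homographic orbits, and the spiraling near Euler's configuration, to build three-body motions with small angular momentum. The form \eqref{EqVar} of the variational equation is due to Meyer and Schmidt \cite{MS}; see \cite{ZL} for the Euler case. Tsygvintsev's work \cite{Ts} on the monodromy along the parabolic Lagrange orbit suggested looking for the explicit solution \eqref{EqExplicit}.

\subsection{Plan of the paper}
Section \ref{ScMain} derives Theorem \ref{ThMain} from an inductive step, Proposition \ref{PrStep}. Sections \ref{ScEuler} and \ref{ScPar} contain the facts about three bodies that we need. Sections \ref{ScLoc} and \ref{ScGlob} estimate the passage near a triple collision and the flight which follows it. In Section \ref{ScHit} we find an orbit ending in the next triple collision, and in Section \ref{ScAvoid} we remove its binary collisions. Appendix \ref{ApLC} treats the perturbed binary, and Appendix \ref{ApTools} contains two general tools.

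\section{Proof of the main theorem}\label{ScMain}

\subsection{Idea of the proof}
The bodies $Q_1,Q_3,Q_4,Q_2$ lie close to a line, in this order. Suppose that the first three collide in Euler's configuration, along an axis which misses the direction of $Q_2$ by a small angle $\alpha$. A nearby orbit with a little angular momentum turns through almost $2\pi$ and expands again. While it is still very small it can break up into $Q_1$ and a very fast binary. We want this binary to have an exact Euler collision with $Q_2$.

The binary must first be aimed. A bending oscillation of the triple shortens its turn by a positive definite quadratic amount, and we use this to cancel $\alpha$.

The binary must also arrive degenerate and aligned with its velocity relative to $Q_2$. Since $Q_2$ moves sideways, this velocity is not parallel to the velocity relative to $Q_1$. So the binary has to leave $Q_1$ with a small but \emph{nonzero} bending. The bending decays while the triple expands, and its phase is free, so every small nonzero value is available.

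A degree argument meets these requirements simultaneously. The resulting orbit may contain collisions of $Q_3$ with $Q_4$, and we remove them by analytic continuation along the manifold of triple collision orbits.

\subsection{Main ingredients}
For $a,b\in\C$ write $\langle a,b\rangle=\Re(\bar ab)$ and $a\times b=\Im(\bar ab)$. Let $M=m_3+m_4$, let $B$ be the center of mass of $Q_3,Q_4$, and put
\[
x=Q_4-Q_3,\quad R_1=B-Q_1,\quad R_2=Q_2-B,\quad \mu_0=\frac{m_3m_4}{M},\quad \mu_i=\frac{m_iM}{m_i+M}.
\]
For $i=1,2$, \emph{triple $i$} consists of $Q_i,Q_3,Q_4$. Its configuration is $X=(x,R_i)\in\C^2$, with norm $\|X\|^2=\mu_0|x|^2+\mu_i|R_i|^2$. Let $U(X)>0$ be its force function, and set
\[
r=\|X\|,\qquad s=X/r,\qquad p=\sqrt r\,\dot X .
\]
Let $\bc\in\R^2$ be the unit Euler central configuration with the order $1,3,4$ if $i=1$, and $3,4,2$ if $i=2$. Put $k=U(\bc)$ and $v_0=\sqrt{2k}$. The constant $\alpha_0>0$ below depends only on the masses, and is fixed at the end of Section \ref{ScPar}.

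\begin{Def}\label{DefAdm}
A solution has an {\bf Euler collision of type $i$} at time $t_0$ if the following holds as $t\uparrow t_0$. All positions converge, the three limits in triple $i$ coincide, there is no other coincidence, and
\[
(s,p)\to(\mathrm e^{\ii\alpha}\bc,-v_0\mathrm e^{\ii\alpha}\bc),
\]
where the real axis is taken along $(Q_2-Q_1)(t_0)$. The collision is {\bf admissible} if there is no collision on $[0,t_0)$ and
\begin{itemize}
\item[(A1)] $0<|\alpha|<\alpha_0$;
\item[(A2)] the angular momentum of $Q_1,\dots,Q_4$ about their center of mass has a nonzero limit;
\item[(A3)] at time $t_0$ none of $Q_5,\dots,Q_N$ is on the line through $Q_1$ and $Q_2$.
\end{itemize}
\end{Def}

\begin{Prop}\label{PrStart}
For every $h\neq0$ there is a solution of energy $h$ with an admissible collision of type $1$.
\end{Prop}

\begin{Prop}\label{PrStep}
Suppose that the initial condition $P$ leads to an admissible collision of type $i$ at time $t_0$, with $|Q_2-Q_1|(t_0)=D$. For every $\eps>0$ there is an initial condition $P'$ leading to an admissible collision of type $3-i$, whose time $t_0'$ and distance $D'$ satisfy
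\[
|P'-P|+|t_0'-t_0|+|D'-(1+M/m_i)D|<\eps .
\]
\end{Prop}

Proposition \ref{PrStart} is proved in Section \ref{SSGraph}, and Proposition \ref{PrStep} in Sections \ref{ScLoc}--\ref{ScAvoid}.

\subsection{Construction of the singular orbit}
\begin{proof}[Proof of Theorem \ref{ThMain}]
We may assume $\sum\delta_j<\infty$. We construct initial conditions $P_j$ with admissible collisions of alternating types, at times $\hat t_j$ and with distances $D_j$. We also construct nested closed balls $U_j$ centered at $P_j$, and increasing times $t_j<\hat t_j$. Proposition \ref{PrStart} provides $P_1$.

Given $P_j$, take $t_j>\hat t_j-\delta_j/3$ later than the times already chosen. Take it so close to $\hat t_j$ that, at time $t_j$, the colliding triple has diameter less than $1/j$ and $|Q_2-Q_1|>D_j/2$. Choose $U_j$, inside the previous ball, so small that every solution starting in it is collision free on $[0,t_j]$ and satisfies the same two inequalities. Proposition \ref{PrStep} gives $P_{j+1}$ in the interior of $U_j$ with
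\[
t_j<\hat t_{j+1}<t_j+\delta_j/3,\qquad D_{j+1}\geq\Big(1+\frac{M}{m_1+m_2}\Big)D_j .
\]

The solution starting at a point of $\bigcap U_j$ is collision free up to $t^*=\lim t_j<\infty$, and is a shuttling singular solution. If $U_1$ is small, its energy is within a factor $2$ of $h$. The scaling symmetry of \eqref{EqNewton} makes the energy equal to $h$ and multiplies times by less than $3$.
\end{proof}

\section{Euler collisions}\label{ScEuler}
In this section and the next we fix one triple and write $R,\mu$ for $R_i,\mu_i$. Throughout the paper $c$ and $C$ denote positive constants whose values may change.

\subsection{Blow-up}
Let $q=(q_j)$ be the positions of the other $N-3$ bodies, which we call \emph{outer}, relative to the center of mass of the triple. Then $\ddot X=\nabla U(X)+\bF_1(X,q)$ and $\ddot q=\bF_2(X,q)$. Here $\bF_1,\bF_2$ are analytic near $X=0$, and $\bF_1(0,q)=0$. Put $v=\langle s,p\rangle$, $\Upsilon=r^{3/2}\dot q$ and $dt=r^{3/2}d\tau$. In the time $\tau$,
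\begin{equation}\label{EqBlow}
\begin{gathered}
r'=vr,\qquad s'=p-vs,\qquad p'=\nabla U(s)+\tfrac12vp+r^2\bF_1(rs,q),\\
q'=\Upsilon,\qquad \Upsilon'=\tfrac32v\Upsilon+r^3\bF_2(rs,q).
\end{gathered}
\end{equation}
This system is analytic across $r=0$. On $r=0$ the equations for $(s,p)$ describe the isolated three-body problem modulo scaling.

If $H$ and $G$ are the internal energy and angular momentum of the triple, put $e=rH$ and $g=G/\sqrt r$. These are functions of $(s,p)$, and
\begin{equation}\label{EqEG}
e'=ve+O(r^3),\qquad g'=-\tfrac12vg+O(r^3),\qquad v'=e+\tfrac12\|s'\|^2+O(r^3).
\end{equation}

Let $\bc^\perp$ be a real unit vector orthogonal to $\bc$. We write
\[
X=Z\bc+W\bc^\perp,\qquad Y=Y_1+\ii Y_2=W/Z,
\]
and call $\arg Z$ the \emph{direction} of the triple. Let $\mathbb A$ be the operator which represents the form $\sum m_jm_l(\delta Q_j-\delta Q_l)^2/|Q_j-Q_l|^3$ at $\bc$, in the mass metric. The Hessian of $U$ at $\bc$ is $2\mathbb A$ on real vectors and $-\mathbb A$ on imaginary ones. We have $\mathbb A\bc=k\bc$, and we define $\nu$ by $\mathbb A\bc^\perp=\nu k\bc^\perp$. Thus
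\begin{equation}\label{EqU2}
U=\frac k{|Z|}+U_2+O\Big(\frac{|Y|^3}{|Z|}\Big),\qquad U_2=\frac{\nu k}{2|Z|}(2Y_1^2-Y_2^2).
\end{equation}
The next lemma says that we are in the well-known spiraling case (see \cite{Mo,MMS}). It is the only place where \eqref{EqLabel} is used.

\begin{Lm}\label{LmNu}
For both triples, $\nu>9/8$.
\end{Lm}
\begin{proof}
Call the masses $m_a,m_b,m_c$, with $m_b$ in the middle and $m_a\geq m_b$. Scale the configuration so that the gaps $d$, between $a$ and $b$, and $\bar d$, between $b$ and $c$, have sum $1$. Let $\lambda$ and $\nu\lambda$ be the eigenvalues of $\mathbb A$ at this scale. The equations of a central configuration give
\[
\frac{m_a+m_b}{d^3}=\lambda+m_c\frac{1+\bar d}{\bar d^2},\qquad \frac{m_b+m_c}{\bar d^3}=\lambda+m_a\frac{1+d}{d^2},
\]
and $\lambda=m_a+m_c+m_b(d^{-2}+\bar d^{-2})$. The trace of $\mathbb A$ is the sum of the two left sides and of $m_a+m_c$. Hence
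\[
(\nu-1)\lambda=m_a(1+d^{-1}+d^{-2})+m_c(1+\bar d^{-1}+\bar d^{-2}).
\]
If $d\leq1/2$, then $\lambda\leq m_a+m_c+2m_ad^{-2}$, so $\nu-1\geq1/2$. If $d\geq1/2$, then $\lambda\leq2m_ad^{-3}$, so $\nu-1\geq(d+d^2+d^3)/2\geq7/16$.
\end{proof}

Modulo rotations, the $(s,p)$ space has dimension six. On $r=0$ it contains the rest points $O^\pm=(\bc,\pm v_0\bc)$. Linearizing along the homothetic orbit of zero energy gives solutions $Y_1=r^m$ with $m(2m+1)=1+2\nu$, and $Y_2=r^m$ with $m(2m+1)=1-\nu$. Define $\kappa>3/2$ and $\beta>0$ by
\[
\kappa(2\kappa-1)=1+2\nu,\qquad 4\beta=\sqrt{8\nu-9}.
\]
Near each of $O^\pm$ we can then use analytic coordinates $(e,y,\sigma,g,z)\in\R^4\times\C$ in which the linear part is diagonal. The eigenvalues, divided by $v_0$, are
\[
\begin{array}{c|ccccc}
 &e&y&\sigma&g&z\\ \hline
O^-&-1&\kappa&\frac12-\kappa&\frac12&\frac14+\ii\beta\\[2pt]
O^+&1&\kappa-\frac12&-\kappa&-\frac12&-\frac14+\ii\beta
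\end{array}
\]
We take $e,y,\sigma$ even and $g,z$ odd under complex conjugation of the plane. The collinear problem is $\{g=z=0\}$.

We also use the angular momentum $J$ and the Runge--Lenz vector $A$ of the binary:
\[
J=x\times\dot x,\qquad A=M\frac x{|x|}+\ii J\dot x,\qquad \psi=\arg(A/R),\qquad w=(J,\psi).
\]
Near $O^\pm$, the odd functions $\hat w=(J/\sqrt r,\psi)$ and $g$ have independent differentials. So $\hat w$ may replace $z$ as a coordinate. We write $w_i,\psi_i,G_i,H_i$ when the triple has to be specified.

\subsection{The manifold of collision orbits}\label{SSGraph}
The set
\[
\cE=\{r=0,\ \Upsilon=0,\ s=\mathrm e^{\ii\alpha}\bc,\ p=-v_0s\}
\]
is a normally hyperbolic manifold of rest points of \eqref{EqBlow}, with coordinates $(\alpha,q)$. The stable variables are $r,\Upsilon,e,\sigma$, and the unstable ones are $y,g,z$. Points of its stable manifold with $r>0$ lead to Euler collisions. The unstable manifold of a point of $\cE$ lies in $\{r=e=0,\ \Upsilon=0,\ q=\mathrm{const}\}$.

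Let $\bar t$ bound the time to collision of a triple of size $1$ on the local stable manifold of $O^-$. Call $(q,\Upsilon)$ \emph{regular} if the points $q_j+t\Upsilon_j$ are distinct and nonzero for $0\leq t\leq\bar t$.

\begin{Lm}\label{LmGraph}
There is $\sigma_0>0$ with the following property. Fix a small $e_0>0$ and let $(q,\Upsilon)$ range over a small neighborhood of a compact regular set. For $|\sigma|<\sigma_0$ and small $r$, the points of $\{e=-e_0\}$ which converge to $\cE$, with $(s,p)$ remaining near $O^-$, form an analytic graph
\begin{equation}\label{EqGraph}
(y,g,\hat w)=(\Gamma_0(\sigma),0,0)+r^3\Gamma_1(\sigma,\alpha,r,q,\Upsilon),
\end{equation}
where $\alpha$ is the direction of the triple. The limit point in $\cE$ depends analytically on the point of the graph, and has direction $\alpha$ when $r=0$.
\end{Lm}
\begin{proof}
On $r=0$ the motion of $(s,p)$ does not depend on $(q,\Upsilon)$, and the outer bodies move uniformly. The stable manifold of $O^-$ is two-dimensional, as it is for the collinear problem, so it is collinear. This proves the statement on $r=0$.

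Near $\cE$ the analytic stable manifold theorem extends the graph to small $r$. Transporting it backward by the flow for a fixed time, and applying the implicit function theorem, covers the given compact set.

Finally, $r,q,\Upsilon$ enter the equations for $(s,p)$ only through a term divisible by $r^3$. Treat this factor as an additional stable variable, with equation $(r^3)'=3vr^3$. The graph is analytic in that variable and equals $(\Gamma_0,0,0)$ where it vanishes. This gives \eqref{EqGraph}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PrStart}]
Choose a point of $\cE$ for triple $1$ satisfying (A1) and (A3), and outer velocities $V$ with $q_2\times V_2\neq0$. Take the point of the local stable manifold with these $\alpha$ and $q$, with $\sigma=0$, $\Upsilon=r^{3/2}V$, and with a fixed small $e$ of the sign of $h$. For small $r>0$ it leads to an admissible collision, and its total energy is $e/r+O(1)$. Now rescale.
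\end{proof}

\subsection{Collinear ejection}
Consider the isolated collinear triple, with $x\geq0$ and $R>0$, and with the collisions $x=0$ regularized as in Appendix \ref{ApLC}. Put $\lambda=x/R$, and let $\lambda_*$ be its value at $\bc$. In the region $\lambda\leq\lambda_*$ the single body is at distance at least $cR$ from the other two, and
\begin{equation}\label{EqRdd}
-CR^{-2}\leq\ddot R\leq-cR^{-2}.
\end{equation}
Define
\begin{equation}\label{EqTheta}
E=\frac{|\dot x|^2}2-\frac M{|x|},\qquad \Theta=\frac{\mu|\dot R|^2}{2\mu_0|E|}.
\end{equation}
An orbit with $H\leq0$ \emph{escapes} if it eventually has $\lambda<\lambda_*$, and $\dot R$ has a positive limit $\dot R_\infty$. In that case $E$ has a negative limit, and $\Theta$ tends to $\Theta_\infty=\mu\dot R_\infty^2/(\mu\dot R_\infty^2-2H)$. By \eqref{EqRdd} and \eqref{EqFree}, escape is an open condition, and $\dot R_\infty$ is continuous on it.

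\begin{Lm}\label{LmCol}
\begin{itemize}
\item[(a)] A zero energy orbit which at some moment has $\lambda<\lambda_*$ and $v>v_0$ escapes. From that moment on it has $\lambda<\lambda_*$ and $\dot R>0$. This applies to the zero energy branch $\gamma$ of $W^u(O^+)$ on which $\lambda<\lambda_*$.
\item[(b)] Let $0<\Theta_*<1$. There is a compact arc of escaping orbits of negative energy in $W^u(O^+)$ such that $\Theta_\infty-\Theta_*$ has opposite signs at its two ends. These orbits have $\lambda<\lambda_*$ and $\dot R>0$ at all times.
\end{itemize}
\end{Lm}
\begin{proof}
(a) By \eqref{EqEG}, $v$ is nondecreasing. So $2U(s)=\|p\|^2\geq v^2>2k$, and the shape never returns to $\bc$.

Zero energy implies $|x\dot x|\leq C\sqrt R$. If $v$ were bounded, then $\sqrt R\dot R$ and $RE$ would be bounded. The orbit would stay in a compact part of the regularized phase space modulo scaling. On its $\omega$-limit set $v$ would be constant, so $s'=0$ there. This would give a second central configuration with the same order of the bodies, contrary to Euler's uniqueness theorem.

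Hence $v\to\infty$ and $\sqrt R\dot R\to\infty$. By \eqref{EqRdd}, $\dot R^2/2-C/R$ is nondecreasing while $\dot R>0$, so $\dot R_\infty>0$. Since $\ddot R<0$, we have $\dot R>0$ at the earlier times too.

(b) By homogeneity, $\Pi=R^2\dot\lambda$ satisfies $\dot\Pi=R\ddot x-x\ddot R=\Psi'(\lambda)/R$ for some function $\Psi$. The Sundman-type function $\Lambda=\Pi^2/(2R)-\Psi(\lambda)$ is continuous through binary collisions, and
\[
\dot\Lambda=-\dot R\,\Pi^2/(2R^2).
\]
At ejection from $O^+$ it equals $-\Psi(\lambda_*)$. Therefore an ejection orbit which starts with $\lambda<\lambda_*$ cannot return to $\lambda_*$ as long as $\dot R\geq0$.

The functions $e$ and $\lambda-\lambda_*$ are coordinates on the surface $W^u(O^+)$ near $O^+$. Parametrize the orbits in the quadrant $e\leq0$, $\lambda\leq\lambda_*$ by a transversal arc $[0,1]$, on which we set $r=1$. Let $0$ correspond to $\gamma$ and $1$ to the homothetic orbit of negative energy.

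The parameters for which $\dot R$ vanishes at some time form an open set containing $1$. Those for which $\dot R$ stays positive and $\dot R_\infty>0$ form a disjoint open set containing $0$. Let $[0,a)$ be the component of $0$ in the second set. At $a$ we have $\dot R>0$ forever, $\dot R_\infty=0$ and $H<0$. Since $\dot R$ decreases along orbits, $\dot R_\infty\to0$ as the parameter increases to $a$. So $\Theta_\infty$ is continuous on $[0,a)$, equals $1$ at $0$, and tends to $0$ at $a$. This proves (b).
\end{proof}

\section{The parabolic connection}\label{ScPar}
Here the triple is isolated and has zero energy. Modulo scaling and rotation, its phase space has dimension five. Both $W^u(O^-)$ and $W^s(O^+)$ have dimension four. They contain Euler's parabolic orbit, on which $W=0$ and
\begin{equation}\label{EqParabola}
Z=\frac{G^2}{2k}\Big(1+\ii\tan\frac f2\Big)^2,\qquad t=\frac{G^3}{2k^2}\Big(\tan\frac f2+\frac13\tan^3\frac f2\Big),\qquad |f|<\pi,
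\end{equation}
with $G>0$. This orbit crosses $\{v=0\}$ transversally, at a point which we call $o$.

\subsection{Transversality}
On $W^s(O^+)\cap\{v=0\}$, near $o$, define
\[
z_\infty=\lim_{\tau\to\infty}\exp\big((\tfrac14-\ii\beta)v_0\tau\big)\,z(\tau).
\]
Since $z$ is the weakest stable mode, the nonlinear terms contribute an exponentially convergent integral, and so do their derivatives with respect to the initial point. Thus the limit exists and is $C^1$. On the parabolic orbit $z=O(g)$, so $z_\infty(o)=0$.

\begin{Lm}\label{LmTrans}
The manifolds $W^u(O^-)$ and $W^s(O^+)$ are transversal along \eqref{EqParabola}. So near $o$ their intersection meets $\{v=0\}$ in a surface $\cC$. The map $z_\infty:\cC\to\C$ is a local diffeomorphism at $o$.
\end{Lm}
\begin{proof}
The normal variational equation is $\ddot W=\nabla_WU_2$. In terms of $Y$, with primes denoting $d/df$ in this proof, it reads
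\begin{equation}\label{EqVar}
Y_1''-2Y_2'=\frac{aY_1}{1+\cos f},\qquad Y_2''+2Y_1'=\frac{(1-\nu)Y_2}{1+\cos f},\qquad a=1+2\nu .
\end{equation}
Let $\mathcal V_\pm$ be the three-dimensional space of solutions which decay as $f\to\pm\pi$. Modulo the flow direction, these are the tangent spaces of $W^s(O^+)$ and $W^u(O^-)$. In $\mathcal V_\pm$, the solutions which decay faster than $|Z|^{-1/4}$ form a line, and they decay like $|Z|^{-\kappa}$. Let $Y^\pm$ span this line. The kernel of $dz_\infty$ on $\mathcal V_+$ is spanned by $Y^+$. The symmetry $Y(f)\mapsto\overline{Y(-f)}$ exchanges the two ends. Therefore both claims follow once we show that $Y^-$ is unbounded as $f\to\pi$.

Let $\Phi$ solve the scalar equation $\Phi''=a\Phi/(1+\cos f)$, and put
\begin{equation}\label{EqExplicit}
\begin{aligned}
Y_1&=\big(3\nu(\nu+1)-2a\cos f\big)\Phi-2(2\nu-\cos f)\sin f\;\Phi',\\
Y_2&=2a\sin f\;\Phi-2(1+\cos f)(\nu+1-\cos f)\Phi'.
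\end{aligned}
\end{equation}
One differentiation gives
\begin{align*}
Y_1'-2Y_2&=-2a^2\tan(f/2)\,\Phi+(3\nu^2+7\nu+2-2a\cos f)\Phi',\\
Y_2'+2Y_1&=2(\nu-1)\big((\nu+1)\Phi-\sin f\;\Phi'\big),
\end{align*}
and a second gives \eqref{EqVar}.

The scalar equation has regular singular points at $\pm\pi$, where solutions behave like $(1+\cos f)^\kappa$ or $(1+\cos f)^{1/2-\kappa}$. Take $\Phi\sim(1+\cos f)^\kappa$ at $-\pi$. Then \eqref{EqExplicit} is a multiple of $Y^-$. This $\Phi$ is positive, convex and increasing, so at $\pi$ it has the second behavior. Consequently $\Phi\to\infty$ and $-\sin f\,\Phi'/\Phi\to1-2\kappa$ as $f\to\pi$. It follows that
\[
\frac{Y_1}{\Phi}\to3\nu(\nu+1)-4a(\kappa-1)=\frac14(\kappa-1)(2\kappa-3)(6\kappa^2-7\kappa-1).
\]
The right side is positive because $\kappa>3/2$.
\end{proof}

\subsection{The angle of rotation}
Along an orbit through $\cC$ the direction of the triple has limits at both ends. Write their difference as $2\pi-\Delta$. The function $\Delta$ is smooth on $\cC$, because the limit point depends smoothly on a point of the stable or unstable manifold of a circle of rest points. Also $\Delta(o)=0$.

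\begin{Lm}\label{LmRot}
The function $\Delta$ has a nondegenerate minimum at $o$.
\end{Lm}
\begin{proof}
Write $\ddot Z=-kZ/|Z|^3+\bF$. By \eqref{EqU2}, $\bF=\nabla_ZU_2+O(|Y|^3/|Z|^2)$, where the gradient is taken at fixed $W$. The vector $A_Z=kZ/|Z|+\ii(Z\times\dot Z)\dot Z$ is asymptotic to $kZ/|Z|$ at both ends. Hence
\[
\Delta=-\int\Im(\dot A_Z/A_Z)\,dt,\qquad \dot A_Z=\ii(Z\times\bF)\dot Z+\ii(Z\times\dot Z)\bF .
\]
In the time $\tau$ the integrand is $O(|Y|^2)$. On the orbit through a point of $\cC$ at distance $\eps$ from $o$ we have $|Y|\leq C\eps\exp(-c|\tau|)$. So $d\Delta(o)=0$. By dominated convergence, the quadratic part $\Delta_2$ is obtained by taking $Z$ from \eqref{EqParabola}, $W$ from the variational equation, and $\bF=\nabla_ZU_2$.

On \eqref{EqParabola} we have $A_Z=-k$ and $\ii Z\Re\dot Z+G=(k/G)(2Z-3t\dot Z)$. Since $U_2$ is homogeneous of degree $-3$ in $Z$ at fixed $W$,
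\[
\Delta_2=\frac1G\int\langle\nabla_ZU_2,\,2Z-3t\dot Z\rangle\,dt=-\frac3G\int(2U_2+t\,\partial_tU_2)\,dt .
\]
Here $\partial_t$ acts through $Z(t)$. The variational equation shows that
\[
\cD=t\big(\tfrac12|\dot W|^2-U_2\big)-\tfrac12\langle W,\dot W\rangle
\]
satisfies $\dot\cD=-2U_2-t\,\partial_tU_2$. Thus $\Delta_2=\frac3G\big(\cD(+\infty)-\cD(-\infty)\big)$.

As $|t|\to\infty$ we have $k/|Z|^3\sim2/(9t^2)$. A solution in $\mathcal V_-\cap\mathcal V_+$ has $Y_2=O(|Z|^{-1/4})$ and $Y_1=o(|Z|^{-1/4})$. Therefore
\[
\cD=\frac t2\Big|\dot W-\frac W{2t}\Big|^2+\Big(\frac\nu9-\frac18\Big)\frac{|W|^2}t+o(1).
\]
By Lemma \ref{LmNu}, $\cD(-\infty)\leq0$. For a nonzero tangent vector to $\cC$, Lemma \ref{LmTrans} gives $dz_\infty\neq0$. So $|W|^2/t+t|\dot W|^2$ stays away from zero as $t\to+\infty$, and $\cD(+\infty)>0$.
\end{proof}

We now fix $\alpha_0$. By the Morse lemma we can take it so small that, for both triples, $\{\Delta\leq2\alpha_0\}$ is a disc around $o$ on which $\Delta$ is the square of a radial coordinate. We also require that on this disc the two manifolds be transversal and $z_\infty$ be an embedding.

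\section{$C^0$ estimates for the local map}\label{ScLoc}
We begin the proof of Proposition \ref{PrStep}. The relabeling $1\leftrightarrow2$, $3\leftrightarrow4$ and a reflection allow us to assume $i=1$ and $\alpha>0$. Take the real axis along $(Q_2-Q_1)(t_0)$. Let $q_j^*$ and $V_j$ be the limits at $t_0$ of the outer positions and velocities. These exist because the outer accelerations are bounded. We have $q_2^*=D$. Since $G_1\to0$ at the collision, condition (A2) says that
\begin{equation}\label{EqSide}
\Im V_2\neq0 .
\end{equation}
By (A3) we can fix a small $\theta_0\in(0,\alpha)$ such that no $q_j^*$ with $j\geq5$ lies in the double sector of half-angle $2\theta_0$ around the real axis.

Near $O^+$ we straighten the invariant manifolds of the zero energy system. Thus, on $\{e=0\}$, the stable manifold is $\{y=0\}$, and $\gamma$ is the positive $y$-axis. Fix a small $d>0$. We call the set $\{|y|\leq d,\ |(\sigma,g,z)|\leq d\}$ the \emph{block}. Parametrize $\gamma$ as a solution on the real axis which has $r=1$ and $y=d$ at $t=0$.

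\subsection{A family of initial conditions}
On the annulus $\{|\Delta-\alpha|\leq\theta_0\}\subset\cC$ use the coordinate $\theta=\alpha-\Delta$ and an angle $\phi\in\T$. A connecting orbit with these coordinates and initial direction $\alpha$ has final direction $\theta$. Let $u$ be a further coordinate on $W^u(O^-)\cap\{v=0\}$, vanishing on $\cC$.

Follow these points for a long fixed time, and then restrict to $|u|\leq u_0$ with $u_0$ small. By Lemma \ref{LmTrans}, after changing the sign of $u$ if necessary, they lie in the interior of the block and
\begin{equation}\label{EqEntry}
\operatorname{sign}y=\operatorname{sign}u,\qquad |g|<|z|/2,\qquad z\text{ is homotopic to }\mathrm e^{\pm\ii\phi}\text{ in }\C\setminus\{0\}.
\end{equation}
Lift them to the unstable manifold of the point $(\alpha,q^*)\in\cE$. We call the lifts the \emph{ideal entry points}.

Now apply Lemma \ref{LmDeng}. Take the stable and central data from a late point of the orbit of $P$. Take the unstable data from the ideal entry points, moved backward by a fixed time. For large $T$ we obtain initial conditions $P(u,\theta,\phi,T)$ which depend continuously on the parameters and tend uniformly to $P$ as $T\to\infty$. Their orbits reach the block at \emph{entry points} which tend uniformly to the ideal ones. The estimates in Lemma \ref{LmDeng} bound $\int|v+v_0|\,d\tau$ up to entry, so
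\begin{equation}\label{EqEntrySize}
c\exp(-v_0T)\leq r\leq C\exp(-v_0T)\quad\text{at the entry point.}
\end{equation}

We use two small parameters, $\eta$ and $\rho_0$.

{\bf Convention.} {\it From now on, $o(1)$ denotes a quantity whose supremum over the family satisfies $\lim_{\eta\to0}\limsup_{\rho_0\to0}\sup|o(1)|=0$. Constants do not depend on $\eta$ or $\rho_0$ unless this is indicated. All statements hold for small $\eta$, and for $\rho_0$ small depending on $\eta$.}

Define $T_1<T_2$ by $\exp(-v_0T_1)=\eta\rho_0$ and $\exp(-v_0T_2)=\rho_0^{10}$. The parameters range over
\begin{equation}\label{EqParam}
|u|\leq u_0,\qquad|\theta|\leq\theta_0,\qquad\rho_0\leq\rho\leq2\rho_0,\qquad\phi\in\T,\qquad T_1\leq T\leq T_2 .
\end{equation}

\subsection{The exit from the block}
After entry, stop the orbit at the first moment when $|y|=d$ or $r=\rho$. We call this the \emph{exit}. At the exit put
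\[
F_1=y/d-r/\rho .
\]
Thus $F_1=0$ exactly when $y=d$ and $r=\rho$ hold together.

\begin{Lm}\label{LmLoc}
The function $F_1$ is continuous, and has the sign of $u$ when $u=\pm u_0$. On $\{F_1=0\}$ the following holds at the exit.
\begin{itemize}
\item[(a)] The time is $t_0+o(1)$, and $q=q^*+o(1)$, $\dot q=V+o(1)$. The triple has direction $\theta+o(1)$, and $(e,\sigma,g,z)=o(1)$.
\item[(b)] If $T=T_2$, then $|\hat w|+|g|=O(\rho)$.
\item[(c)] If $T=T_1$, then $|\hat w|\geq c(\eta)>0$ and $|g|=o(1)|\hat w|$. On this set $\hat w$ is homotopic to $\mathrm e^{\pm\ii\phi}$ as a map to $\R^2\setminus\{0\}$.
\end{itemize}
\end{Lm}
\begin{proof}
Near $\cE$ the size $r$ decreases exponentially in $\tau$, and in the block it increases exponentially. So the physical time spent with $r$ below a given small value is small. The outer accelerations are bounded, and before this stage the orbit is close to that of $P$. This gives the first sentence of (a), and shows that the outer energy stays bounded. By conservation of the total energy, $H_1$ is bounded, so $e=O(r)$.

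In the block we therefore have
\begin{equation}\label{EqBlock}
\begin{gathered}
y'=v_0\big(\kappa-\tfrac12+O(d)\big)y+O(r),\qquad |(\sigma,g,z)|'\leq-\tfrac15v_0|(\sigma,g,z)|+O(r),\\
z'=v_0(-\tfrac14+\ii\beta)z+O(d)(|z|+|g|)+O(r^3),\qquad g'=-\tfrac12vg+O(r^3).
\end{gathered}
\end{equation}
The equation for $z$ has this form because $\{g=z=0\}$ is invariant for the isolated triple at every energy.

By \eqref{EqEntrySize} the orbit enters with $r\leq C\eta\rho_0<\rho$. It can leave the block only through $|y|=d$, and it crosses both this boundary and $r=\rho$ transversally. So the exit and $F_1$ are continuous. If $|u|$ is bounded away from zero, the orbit reaches $y=d\operatorname{sign}u$ in bounded time, with $r=O(\eta\rho_0)$. This gives the sign of $F_1$, and shows that $u=o(1)$ on $\{F_1=0\}$.

On $\{F_1=0\}$, the time spent in the block is $(v_0+O(d))^{-1}\log(\rho/r_{\rm entry})\geq c\log(1/\eta)$. By \eqref{EqBlock}, $(\sigma,g,z)=o(1)$ at the exit. The direction changes at the rate $O(|g|+|z|)$, whose integral has uniformly small tails. On bounded intervals after entry the orbit is $o(1)$-close to the connecting orbit with final direction $\theta$. This proves (a).

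For $T=T_2$ the time in the block is at least $8v_0^{-1}\log(1/\rho_0)$, and (b) follows from \eqref{EqBlock}.

For $T=T_1$ this time is at most $C\log(1/\eta)$, so the terms $O(r^3)$ are negligible as $\rho_0\to0$. Without them the cone $|g|\leq|z|$ is invariant, and inside it $|z|'\geq-0.3v_0|z|$ and $|g|'\leq-0.4v_0|g|$. By \eqref{EqEntry}, $|z|\geq c(\eta)$ throughout the passage, and $|g|=o(1)|z|$ at the exit. The flow is a homotopy between the values of $z$ at entry and at exit. Finally, $\hat w$ differs from a fixed invertible linear function of $z$ by $O(d|z|+|g|)$. This proves (c).
\end{proof}

\section{$C^0$ estimates for the global map}\label{ScGlob}
Assume $F_1=0$, and continue the orbit with the collisions of $Q_3$ and $Q_4$ regularized. Put $\chi=1/\rho$. Multiply lengths by $\chi$, times by $\chi^{3/2}$ and velocities by $\sqrt\rho$. Reset the exit time to $0$, and use the inertial frame in which the center of mass of triple $1$ is then at rest at the origin.

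By Lemma \ref{LmLoc}(a), triple $1$ starts $o(1)$-close to $\mathrm e^{\ii\theta}\gamma(0)$, with $w_1(0)=\hat w$ and $G_1(0)=g$. The outer bodies start at $\chi(q_j^*+o(1))$, with velocities $\sqrt\rho\,(V_j+o(1))$. Define times $t_m<t_a$ by
\[
\Re R_1(t_m)=\Re R_2(t_m),\qquad \Re R_2(t_a)=\sqrt\chi .
\]

\subsection{Aiming the binary}
\begin{Lm}\label{LmFlight}
The times $t_m$ and $t_a$ are of order $\chi$, and depend continuously on the parameters. Uniformly on $[0,t_a]$, the quantities $E,\dot B,\dot Q_1$ differ by $o(1)$ from their values on $\mathrm e^{\ii\theta}\gamma(t)$, and the remaining single bodies have velocities $o(1)$. For a constant $c_1>0$,
\begin{equation}\label{EqAim}
G_2(t_a)=-c_1\chi(\sin\theta+o(1)).
\end{equation}
\end{Lm}
\begin{proof}
On bounded time intervals this is continuous dependence on initial data. By Lemma \ref{LmCol}(a), the values on $\gamma$ converge, with $E<0$ in the limit and with $B$ and $Q_1$ moving apart.

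As long as the stated approximations hold, $|R_1|$ grows linearly and $\Re R_2$ decreases linearly. By the choice of $\theta_0$, the bodies $Q_5,\dots,Q_N$ stay at distance at least $c\chi$ from all the others. By \eqref{EqFree}, the total change of $E$ and of the velocities between a time $t\geq1$ and $t_a$ is $O(t^{-1}+\chi^{-1/2})$. So the approximations persist up to $t_a$. Substituting them in $G_2=\mu_2R_2\times\dot R_2+\mu_0J$ gives \eqref{EqAim}.
\end{proof}

Introduce another parameter $b\in[-1,1]$, and set
\[
F_2=G_2(t_a)-b\rho_0 .
\]
By \eqref{EqAim}, $F_2$ has opposite signs for $\theta=\pm\theta_0$, and $\theta=o(1)$ where $F_2=0$.

\subsection{Switching from one triple to the other}
The next lemma is where the sideways motion \eqref{EqSide} enters.

\begin{Lm}\label{LmSwitch}
If $F_1=F_2=0$, then $w_1=o(1)$ on $[0,t_m]$ and
\begin{equation}\label{EqSwitch}
w_2(t_m)=w_1(t_m)+\big(0,\ \sqrt\rho\,(c_2+o(1))\big),
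\end{equation}
where $c_2\neq0$ is a constant.
\end{Lm}
\begin{proof}
Lemma \ref{LmTransv} for triple $1$ gives $w_1=o(1)$ on $[0,t_m]$ and $G_1(t_m)=O(1)$. On $[t_m,t_a]$ the outer torque on triple $2$ is $O(1/\chi)$, so $G_2(t_m)=O(1)$ as well. Hence $R_i\times\dot R_i=O(1)$ at $t_m$, while $|R_i|\geq c\chi$. At that moment, therefore,
\[
\psi_2-\psi_1=\arg R_1-\arg R_2=\arg\dot R_1-\arg(-\dot R_2)+O(\rho).
\]
The position of $Q_2$ relative to the center of mass of triple $1$ is $q_2=R_2+\frac{m_1}{m_1+M}R_1$. On $[0,t_m]$ we have $\ddot q_2=O(\chi^{-2})$, because the forces inside triple $1$ cancel. So $\dot q_2(t_m)=\sqrt\rho\,(V_2+o(1))$. Since $\arg\dot R_1=o(1)$,
\[
\dot R_1\times\dot R_2=\dot R_1\times\dot q_2=\sqrt\rho\,|\dot R_1|\,(\Im V_2+o(1)).
\]
Dividing by $|\dot R_1||\dot R_2|$ and using \eqref{EqSide} gives \eqref{EqSwitch}.
\end{proof}

\subsection{The arrival}
For a large constant $L$, to be fixed before $\eta$, consider the sections
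\[
\cS_i=\{|R_i||E|=L\},\qquad i=1,2 .
\]
By \eqref{EqFree}, $|R_i||E|$ is strictly monotone along our orbits near $\cS_i$, so the crossing points are continuous. Let $\ell$ be the eccentric anomaly of the binary. Up to scaling and rotation, an incoming collinear state on $\cS_2$ is determined by $\ell$ modulo $2\pi$ and by the ratio $\Theta$ of \eqref{EqTheta} for triple $2$. The same holds for outgoing states on $\cS_1$, with the ratio for triple $1$.

We lift $\ell$ to $\R$ along the orbit, starting on $\cS_1$, where it is close to its value on $\gamma$. Put
\[
\Theta_*=\frac{m_1m_2}{(m_1+M)(m_2+M)}\in(0,1).
\]

\begin{Lm}\label{LmArr}
If $F_1=F_2=0$, the orbit reaches $\cS_2$. There, for a constant $c_3>0$,
\[
w_2=o(1),\quad G_2=b\rho_0+O(\rho^{3/2}),\quad \Theta=\Theta_*+O(1/L)+o(1),\quad \ell=\frac{c_3+o(1)}\rho .
\]
\end{Lm}
\begin{proof}
We apply Lemma \ref{LmTransv} to triple $2$ for $t\geq t_m$. Together with Lemma \ref{LmSwitch}, it shows that $w_2$ remains $o(1)$, and that $G_2$ changes by $O(\chi^{-3/2})$ after $t_a$. So $\dot R_2$ remains almost opposite to $R_2$. By \eqref{EqFree}, $E$ and $\dot R_2$ change by $O(1/L)$ between $t_a$ and $\cS_2$. Thus the hypotheses of Lemma \ref{LmTransv} persist until the section is reached.

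On $\gamma$ the energy is zero, so in the limit $\mu_1\dot R_1^2=2\mu_0|E|$. Also $\dot B=\frac{m_1}{m_1+M}\dot R_1$. This gives the value $\frac{\mu_2}{\mu_1}\big(\frac{m_1}{m_1+M}\big)^2=\Theta_*$ for the ratio. Finally, the flight lasts $(\mathrm{const}+o(1))\chi$. Outside a fraction $o(1)$ of this time, the period of the binary is within $o(1)$ of its limit on $\gamma$. This gives the formula for $\ell$.
\end{proof}

\section{Reaching the next triple collision}\label{ScHit}
Apply Lemma \ref{LmCol}(b) to triple $2$ and $\Theta_*$, and reverse time. For small $e_0$, the resulting collision orbits cross $\{e=-e_0\}$ near $O^-$ along an arc $y=\Gamma_0(\sigma)$, where $\sigma_-\leq\sigma\leq\sigma_+$. Thicken it to the rectangle of collinear states
\[
y=\Gamma_0(\sigma)+\bar y,\qquad\sigma_-\leq\sigma\leq\sigma_+,\qquad|\bar y|\leq y_0 .
\]
If $y_0$ is small, all these states escape in backward time, and $\Theta_\infty-\Theta_*$ has opposite signs on the sides $\sigma=\sigma_\pm$. For large $L$ their orbits cross $\cS_2$ with continuous data $\bar\Theta(\sigma,\bar y)$ and $\bar\ell(\sigma,\bar y)\in\R$. Moreover $\bar\Theta\to\Theta_\infty$ uniformly as $L\to\infty$.

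Let $\cX$ be the part with $r>0$ of the graph \eqref{EqGraph} for triple $2$.

\begin{Lm}\label{LmHit}
Some orbit of the family $P(u,\theta,\phi,T)$, with binary collisions regularized, reaches $\cX$ and satisfies the estimates of Sections \ref{ScLoc} and \ref{ScGlob}.
\end{Lm}
\begin{proof}
We use Lemma \ref{LmDegree}. The annulus is $\{(\phi,T)\}$. The six interval parameters, in order, are
\[
u,\quad\theta,\quad\sigma,\quad\rho,\quad\bar y,\quad b.
\]
Let $K_j$ be the set where $F_1=\dots=F_j=0$. The functions $F_1$ and $F_2$ have been defined, and have the required signs.

{\bf Step 1, energy and phase.} On $K_2$ put $F_3=\Theta-\bar\Theta(\sigma,\bar y)$, where $\Theta$ is measured on $\cS_2$. By Lemma \ref{LmArr}, for large $L$ it has opposite signs on $\sigma=\sigma_\pm$.

Choose an integer $n$ with $|2\pi n-3c_3/(4\rho_0)|\leq\pi$. On $K_3$ put $F_4=\ell-\bar\ell(\sigma,\bar y)-2\pi n$. It is positive for $\rho=\rho_0$ and negative for $\rho=2\rho_0$.

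{\bf Step 2, the variables $y$ and $g$.} On $K_4$ the state of triple $2$ on $\cS_2$ is $o(1)$-close, up to a bounded change of scale, to the collinear state labeled $(\sigma,\bar y)$. The outer bodies are at distance at least $c\chi$. So the orbit follows this collinear orbit for a bounded time, and reaches $\{e=-e_0\}$ within $o(1)$ of the corresponding point of the rectangle. Call this moment $t_e$.

In the original units, $r$ and $\Upsilon$ are then $O(\rho)$, and $q$ is $o(1)$-close to a fixed configuration of distinct nonzero points. So Lemma \ref{LmGraph} applies. Let $(F_5,F_6,F)\in\R\times\R\times\R^2$ be the left side of \eqref{EqGraph} minus the right side, evaluated at time $t_e$. Then
\[
F_5=\bar y+o(1),\qquad F_6=g+O(\rho^3),\qquad F=\hat w+O(\rho^3).
\]
Here $g$ is $b\rho_0+O(\rho^{3/2})$ multiplied by a positive factor bounded above and below. So $F_5$ and $F_6$ have the required signs on $\bar y=\pm y_0$ and on $b=\pm1$ respectively.

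{\bf Step 3, the winding numbers.} On $K_6\cap\{T=T_2\}$, Lemmas \ref{LmLoc}(b) and \ref{LmTransv} give $w_1(t_m)=O(\rho)$. By \eqref{EqSwitch}, $w_2(t_m)=\sqrt\rho\,((0,c_2)+o(1))$. This map is homotopic to a constant in $\R^2\setminus\{0\}$.

On $K_6\cap\{T=T_1\}$, Lemmas \ref{LmLoc}(c) and \ref{LmTransv} give $|w_1(t)|\geq c|w_1(0)|\geq c(\eta)$ on $[0,t_m]$. So $w_1(t_m)$ is homotopic to $\mathrm e^{\pm\ii\phi}$, and by \eqref{EqSwitch} so is $w_2(t_m)$.

In both cases $|w_2(t_m)|\geq c\sqrt\rho$, whereas $G_2(t_e)=O(\rho)$. Lemma \ref{LmTransv} yields $|w_2|\geq c\sqrt\rho$ on all of $[t_m,t_e]$. Hence on both ends of the annulus $F$ does not vanish, and is homotopic to $w_2(t_m)$. By Lemma \ref{LmDegree}, $F$ has a zero in $K_6$.
\end{proof}

\section{Avoiding collisions}\label{ScAvoid}
Let $\mathbf p_0\in\cX$ be the point given by Lemma \ref{LmHit}. Before its final triple collision, the orbit has no collisions except possibly between $Q_3$ and $Q_4$, after the exit and before $t_e$. These are simple zeros of the Levi-Civita variable $\zeta$, so there are finitely many.

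Mark one of them. The function $|\zeta|^2$ has a nondegenerate minimum there, in the regularized time. For $\mathbf p\in\cX$ near $\mathbf p_0$ this minimum persists and depends analytically on $\mathbf p$. We call it the \emph{marked passage}, and denote by $\mathcal J(\mathbf p)$ the value of $J$ at it. By \eqref{EqLC}, the marked passage is a collision if and only if $\mathcal J(\mathbf p)=0$.

\begin{Lm}\label{LmAvoid}
If $L$ is large enough, $\mathcal J$ does not vanish identically near $\mathbf p_0$.
\end{Lm}
\begin{proof}
Suppose that it does. Move $\mathbf p$ along a compact path in $\cX$, and follow the marked passage. Assume that the segment of orbit from this passage to $\mathbf p$ keeps a bounded duration and stays in a compact part of the regularized phase space. Then the set of path parameters up to which the passage can be followed, with $\mathcal J$ vanishing identically nearby, is open. It is also closed, by compactness and the identity theorem. So the marked passage is still a collision at the end of the path.

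We construct such a path, at the end of which $\mathcal J\neq0$. Only the segment matters here; the earlier part of the orbit plays no role.

{\bf Step 1, moving the outer bodies away.} In the coordinates of \eqref{EqGraph}, keep $\sigma,\alpha,q$ and $\Upsilon/r$ fixed, and decrease $r$. Rescale so that triple $2$ has size $1$ at $\mathbf p$, and take this moment as $t=0$. Use the frame of the center of mass of triple $2$ at this moment. In this proof write $\chi=1/r$. It increases from a value $\chi_0$ of order $1/\rho$. At $t=0$ the outer positions are $\chi q$, and the outer velocities do not depend on $\chi$. By \eqref{EqGraph}, the derivative in $\chi$ of the state of the triple is $O(\chi^{-4})$.

Follow the orbit backward. In bounded time it crosses $\cS_2$ and enters the \emph{far region}, where $|R_i||E|\geq L$ for $i=1,2$. Consider it while it stays there and $R_1$ makes a small angle with the real axis. By \eqref{EqFree}, the velocities and $E$ vary by $O(1/L)$. So, in backward time, $|R_2|$ increases linearly and $|R_1|$ decreases linearly from a value of order $\chi$. The bodies $Q_5,\dots,Q_N$ remain at distance at least $c\chi$.

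Use $\ell$, counted from a fixed passage near $\cS_2$, as the independent variable. Let $I$ consist of $E,J,\arg A$ and the velocities of $B$ and of the single bodies. Let $\delta$ denote $\partial/\partial\chi$ at fixed $\ell$. Let $\xi$ consist of $\delta B$, $\delta Q_2$ and the vectors $\delta Q_j-q_j$ for the outer bodies. On $\cS_2$, both $\delta I$ and $\xi$ are $O(\chi^{-3})$.

Put $R=\min(|R_1|,|R_2|)$. The accelerations are $O(R^{-2})$, and the perturbation of the binary is $O(R^{-3})$. Each gains a factor $R^{-1}$ when differentiated in the positions. The constant displacements $q_j$ enter only through interactions with outer bodies. Hence
\begin{align*}
|d\,\delta I/d\ell|&\leq C\big(R^{-2}|\delta I|+R^{-3}|\xi|+|R_1|^{-3}\big),\\
|d\xi/d\ell|&\leq C\big(|\delta I|+R^{-4}|\xi|+|R_1|^{-4}\big),
\end{align*}
with $C$ independent of $L$.

Suppose that $|\delta I|\leq C_1|R_1|^{-2}$ up to some moment, where $C_1\geq1$. The second inequality gives $|\xi|\leq CC_1|R_2|/(\chi|R_1|)$. Insert this in the first, and integrate separately where $R=|R_2|$ and where $R=|R_1|$. The result is $|\delta I|\leq(C+CC_1/L)|R_1|^{-2}$. For large $C_1$ and $L$ this improves the assumption. Therefore, in the far region,
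\begin{equation}\label{EqDer}
\delta I=O(|R_1|^{-2}),\qquad\delta R_1=-q_1+O(|R_1|^{-1}).
\end{equation}

The vector $-q_1$ has argument $o(1)$ and length bounded below. So the angle condition on $R_1$ is preserved as $\chi$ increases, and
\begin{equation}\label{EqMono}
\delta(|R_1||E|)\geq c>0 .
\end{equation}
Thus a marked passage which occurs after the crossing of $\cS_1$ continues to do so for all larger $\chi$, and its segment remains regular.

{\bf Step 2, passages close to $Q_1$.} Suppose now that the marked passage precedes the crossing of $\cS_1$. Let $\vartheta$ be the value of $\ell$ at this crossing, taken in $[0,2\pi)$, plus $2\pi$ for each close passage of the binary after the marked one and up to the crossing. This quantity varies continuously. For $\chi=\chi_0$ the orbit is close to $\gamma$, so $\vartheta$ is bounded in terms of $L$. By \eqref{EqMono}, $\vartheta$ decreases at a definite rate as $\chi$ increases. It reaches $0$ while $\chi-\chi_0$ is still bounded, provided that the segment stays regular until then. We check that it does.

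For $\chi=\chi_0$, the quantities $H_1,G_1,w_1$ are $o(1)$ at the moment when $|R_1|=\sqrt{\chi_0}$. This remains true when $\chi-\chi_0$ is bounded, by \eqref{EqDer} and because $q_1\times\dot R_1=o(1)$. By Lemma \ref{LmTransv} and the bound $|\dot H_1|\leq C|R_1|\chi^{-3}$, it remains true back to $\cS_1$. In particular the angle condition of Step 1 holds. So on $\cS_1$, triple $1$ is $o(1)$-close to the collinear zero energy state with anomaly $\vartheta$ modulo $2\pi$.

Up to scaling, the collinear zero energy states with $x=0$ form a line, parametrized by $v$. The collision on $\gamma$ which corresponds to the marked one has $v=v_1>v_0$. By Lemma \ref{LmCol}(a), every state of this line with $v\geq v_1$ escapes. Let $v_2$ be the value for which the state itself lies on $\cS_1$. The segments from the states $v\in[v_1,v_2]$ to $\cS_1$ form a compact regular family. On this family $\vartheta$ is continuous, and takes every value between $0$ and its value on $\gamma$.

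Consequently our state on $\cS_1$ is $o(1)$-close to the endpoint of a member of this family with almost the same $\vartheta$. Followed backward, our orbit stays close to that member as far as the marked passage. This is the required regularity. Once $\vartheta=0$, Step 1 applies.

{\bf Step 3, a fast flyby.} In all cases we can now let $r\to0$. The segment converges to a segment of an isolated collinear orbit of triple $2$, with the marked collision at a time $t_c<0$. Rotate this orbit to the real axis; $Q_3$ is its leftmost body. Fix $t_f>t_c$ close to $t_c$, and then a small $\eps>0$. Take $r$ very small.

Continue the path by changing only $q_1$ and $\Upsilon_1$. By a small deformation, make
\[
\Upsilon_1=\upsilon\,\mathrm e^{\ii\pi/4},\qquad q_1=-a-t_f\Upsilon_1,
\]
with $a>0$ and a small fixed $\upsilon>0$. Then decrease $a$. Since $t_f<0$, the data for $a\geq0$ range over a compact regular set, so Lemma \ref{LmGraph} applies. For small $\upsilon$, $Q_1$ stays far from $Q_5,\dots,Q_N$.

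In the rescaled picture, $Q_1$ now moves with speed close to $\upsilon/r$ on a nearly straight line. It crosses the axis at an angle close to $\pi/4$, at a time close to $t_f$. As long as its least distance from the triple is at least $2m_1r/(\upsilon\eps)$, the integral of the acceleration it gives to each body of the triple is $O(\eps)$. As $r\to0$ this integral is concentrated at $t_f$, away from the binary collisions. So the segment stays regular and close to the collinear one.

Stop decreasing $a$ when the least distance first equals $2m_1r/(\upsilon\eps)$. The line of $Q_1$ approaches the triple from the left, so this distance is attained at $Q_3$, while $Q_4$ and $Q_2$ remain at distances bounded below. In the limit $r\to0$ the sole effect of $Q_1$ is a jump of $\dot Q_3$ at $t_f$. This jump has length $\eps$ and is perpendicular to $\mathrm e^{\ii\pi/4}$.

The limit orbit is collinear after $t_f$. So just before $t_f$ it has
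\[
|J|=\eps|x(t_f)|/\sqrt2,\qquad|w_2|+|G_2|\leq C\eps .
\]
By \eqref{EqWdot}, $|\dot J|\leq C\eps$ on the preceding time interval of length $2(t_f-t_c)$, with $C$ independent of $t_f$. For small $\eps$ this interval contains the marked passage. Since $|x(t_f)|\geq c(t_f-t_c)^{2/3}$, at that passage
\[
|J|\geq\eps\big(c(t_f-t_c)^{2/3}-C(t_f-t_c)\big)>0,
\]
if $t_f$ was chosen close enough to $t_c$. So $\mathcal J\neq0$ at the end of the path when $r$ is small. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PrStep}]
Fix $L$ large enough for Lemmas \ref{LmHit} and \ref{LmAvoid}, and consider the orbit through $\mathbf p_0$. It starts $o(1)$-close to $P$. The flight takes time $O(\sqrt\rho)$ in the original units, so the Euler collision of type $2$ occurs at $t_0+o(1)$.

By Lemma \ref{LmFlight}, during the flight $B$ moves by $D+o(1)$, $Q_1$ moves by $-(M/m_1)D+o(1)$, and the other single bodies move by $o(1)$. This gives the estimate for $D'$, condition (A3), and the bound $o(1)$ for the new angle $\alpha$. The torque of $Q_5,\dots,Q_N$ on the first four bodies is bounded, so (A2) persists.

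All these properties are open in $\cX$. By Lemma \ref{LmGraph}, the new angle is a nonconstant analytic function near $\mathbf p_0$. By Lemma \ref{LmAvoid}, each of the finitely many binary collisions occurs only on a proper analytic subset, and no new collisions appear near $\mathbf p_0$. Take a point of $\cX$ close to $\mathbf p_0$, outside these subsets and with nonzero angle. Following it back to the initial time gives $P'$.
\end{proof}

\appendix
\section{The perturbed binary}\label{ApLC}
Write $\ddot x=-Mx/|x|^3+\bff$. The Levi-Civita substitution $x=\zeta^2$, $dt=|x|\,d\varsigma$ gives
\[
\zeta_{\varsigma\varsigma}=\tfrac12E\zeta+\tfrac12|\zeta|^2\bar\zeta\,\bff,\qquad E_\varsigma=2\langle\zeta\zeta_\varsigma,\bff\rangle,\qquad2|\zeta_\varsigma|^2=M+E|\zeta|^2 .
\]
Together with the equations for $B$ and the single bodies, this is an analytic system across $x=0$. The functions
\begin{equation}\label{EqLC}
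J=2\zeta\times\zeta_\varsigma,\qquad A=2\zeta_\varsigma^2-E\zeta^2
\end{equation}
are analytic as well, and $|A|^2=M^2+2EJ^2$. Where $E<0$ and $A\neq0$, the quantities $E,J,\arg A$ and the eccentric anomaly $\ell$ are analytic coordinates. Pericenters correspond to $\ell\in2\pi\mathbb Z$, and $\ell_\varsigma=\sqrt{-2E}$ when $\bff=0$.

Suppose that $|x|$ and $|E|$ are bounded, so that $|x||\dot x|$ is bounded. Suppose also that all mutual distances other than $|x|$ are at least $cR$. Then
\begin{equation}\label{EqFree}
|\bff|\leq C|x|R^{-3},\qquad|\dot E|\leq CR^{-3},\qquad|\ddot B|+|\ddot Q_j|\leq CR^{-2}\quad(j\neq3,4).
\end{equation}

\begin{Lm}\label{LmTransv}
Suppose that on a time interval the following holds for triple $i$.
\begin{itemize}
\item $|x|+|E|\leq C$ and $|A|\geq c$.
\item $c\leq|R_i|\leq C\chi$, and $|R_i|$ is monotone, with speed between $c$ and $C$.
\item $Q_i$ is at distance at least $c|R_i|$ from $Q_3$ and $Q_4$.
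\item The outer bodies are at distance at least $c\chi$ from the bodies of the triple.
\end{itemize}
Let $G^0$ be the value of $G_i$ at the end of the interval where $|R_i|$ is least. Then, for all $t,t'$ in the interval,
\[
|G_i(t)-G^0|\leq C|R_i(t)|^3\chi^{-3},\qquad|w_i(t)|\leq C\big(|w_i(t')|+|G^0|+\chi^{-1}\big).
\]
\end{Lm}
In our applications the right side of the second estimate is small. Since $|A|^2=M^2+2EJ^2$, the hypothesis on $A$ then maintains itself.
\begin{proof}
Drop the index $i$. The outer bodies contribute $O(|x|\chi^{-3})$ to $\ddot x$ and $O(|R|\chi^{-3})$ to $\ddot R$. So $|\dot G|\leq C|R|^2\chi^{-3}$, which gives the first estimate.

The part of $\bff$ due to $Q_i$ is a real multiple of $x$ plus $O(|x||R|^{-4})$ times $R$, with a real coefficient. Since $A\times x=-J\langle x,\dot x\rangle$, we have $|x\times R|\leq C|R||w|$. Hence $|x\times\bff|\leq C|x|(|R|^{-3}|w|+\chi^{-3})$. Now use
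\[
\dot J=x\times\bff,\qquad\dot A=\ii(x\times\bff)\dot x+\ii J\bff,\qquad\frac d{dt}\arg R=\frac{G-\mu_0J}{\mu|R|^2}.
\]
They give
\begin{equation}\label{EqWdot}
|\dot w|\leq C|R|^{-2}(|w|+|G|)+C\chi^{-3}.
\end{equation}
We have $\int|R|^{-2}dt\leq C$ and $\int|R|^{-2}|G|\,dt\leq C(|G^0|+\chi^{-1})$. Gronwall's inequality, in either direction of time, finishes the proof.
\end{proof}

\section{Two general tools}\label{ApTools}
The first tool is Deng's lemma, in the special case of a manifold of rest points.

\begin{Lm}[\cite{De,Sch}]\label{LmDeng}
Near a point of a normally hyperbolic manifold of rest points of a smooth vector field, there are coordinates $(x_s,x_u,x_c)$ with the following properties. The stable and unstable manifolds of the individual rest points are $\{x_u=0,\ x_c=\mathrm{const}\}$ and $\{x_s=0,\ x_c=\mathrm{const}\}$. For small data $x_s^0,x_c^0,x_u^1$ and every $T>0$, there is a solution with
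\[
x_s(0)=x_s^0,\qquad x_c(0)=x_c^0,\qquad x_u(T)=x_u^1 .
\]
It depends continuously on the data and on $T$. For $0\leq\tau\leq T$,
\[
|x_s(\tau)|\leq C\mathrm e^{-c\tau},\qquad|x_u(\tau)|\leq C\mathrm e^{-c(T-\tau)},\qquad|x_c(\tau)-x_c^0|\leq C\mathrm e^{-cT}.
\]
\end{Lm}

The second is a variant of the Poincar\'e--Miranda theorem.

\begin{Lm}\label{LmDegree}
Let $K_0=[-1,1]^n\times\T\times[0,1]$, with coordinates $(x_1,\dots,x_n,\phi,t)$. For $j=1,\dots,n$, let $F_j:K_{j-1}\to\R$ be continuous, and let $K_j$ be its zero set. Suppose that $F_j$ is positive on one of the sets $K_{j-1}\cap\{x_j=\pm1\}$ and negative on the other.

Let $F:K_n\to\C$ be continuous, and nonzero for $t=0$ and $t=1$. Suppose that, as a map to $\C\setminus\{0\}$, it is homotopic to $\mathrm e^{\pm\ii\phi}$ on $K_n\cap\{t=0\}$ and to a constant on $K_n\cap\{t=1\}$. Then $F$ has a zero.
\end{Lm}
\begin{proof}
We may assume that $F_j$ has the sign of $x_j$ on the two sets. By Tietze's theorem, extend $F_j$ first to the faces $\{x_j=\pm1\}$, keeping these signs, and then to $K_0$. The common zero set of the extensions is $K_n$.

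Suppose that $F$ has no zero. By Borsuk's homotopy extension theorem, we may assume that $F=\mathrm e^{\pm\ii\phi}$ for $t=0$ and $F=1$ for $t=1$. Extend $F$ to $K_0$ with these values on the whole of the two ends. Then $(F_1,\dots,F_n,F)$ has no zero in $K_0$. On $\partial K_0$, the linear homotopy from this map to
\[
\big(x_1,\dots,x_n,\ (1-t)\mathrm e^{\pm\ii\phi}+t\big)
\]
has no zero either. The last map has exactly one zero in $K_0$, and it is nondegenerate. This contradicts the homotopy invariance of the Brouwer degree.
\end{proof}

\end{document}
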